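\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mM}{\mathbf{M}}
\newcommand{\mY}{\mathbf{Y}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Posterior Resampling, Mutual Information,\\
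and a Short Proof of Fast Spectral Hypergraph Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jambulapati, Liu, and Sidford \cite{JLS23} showed how to compute, in nearly-linear time, a spectral sparsifier with $O(n\eps^{-2}\log n\log r)$ hyperedges for any $n$-vertex hypergraph of rank $r$. We give a short proof of their theorem that needs no nets, covering numbers, or growth functionals. We perturb a worst-case vector by Gaussian noise, resample it from its posterior, and do so once more. The mutual information that survives these two steps telescopes across scales. The same argument removes the factor $\log r$, giving $O(n\eps^{-2}\log n)$ hyperedges in nearly-linear time.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A sparsifier replaces a sum of many terms by a reweighted sum of a few of them that has nearly the same value on every input. For the Laplacian quadratic form of an $n$-vertex graph, sampling edges by effective resistance leaves $O(n\eps^{-2}\log n)$ terms \cite{SS11}, and a matrix concentration inequality makes the analysis brief.

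Soma and Yoshida \cite{SY19} posed the corresponding problem for hypergraphs. Let $\cG=(V,E,v)$ have $n$ vertices, hyperedges $S\subseteq V$ of size at least two, and weights $v_S\ge0$. Its \emph{rank} $r$ is the largest size of a hyperedge, and its \emph{energy} at $x\in\R^V$ is
\[
f_\cG(x):=\sum_{S\in E}v_S\max_{a,b\in S}(x_a-x_b)^2 .
\]
For $\eps\in(0,1]$, a reweighted subhypergraph $\cH$ is an \emph{$\eps$-spectral sparsifier} if $|f_\cH(x)-f_\cG(x)|\le\eps f_\cG(x)$ for all $x$. (Halving $\eps$ gives the form $(1+\eps)^{-1}f_\cH\le f_\cG\le(1+\eps)f_\cH$ used in \cite{JLS23}.)

The energy is not a quadratic form, so matrix concentration does not apply directly. Jambulapati, Liu, and Sidford \cite{JLS23} and Lee \cite{Lee23} independently obtained $O(n\eps^{-2}\log n\log r)$ hyperedges, the former in nearly-linear time. Both proofs pass through Talagrand's growth functional theorem \cite{Tal14}. We prove the following by more elementary means. Since $r\ge2$, it contains the main theorem of \cite{JLS23}.

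\begin{theorem}[Hypergraph sparsification]
\label{thm:main}
Given a hypergraph $\cG=(V,E,v)$ on $n$ vertices, of any rank, and $\eps\in(0,1]$, one can compute in time $\Ot(\sum_{S\in E}|S|)$ a hypergraph that, with high probability in $n$, is an $\eps$-spectral sparsifier of $\cG$ with $O(n\eps^{-2}\log n)$ hyperedges.
\end{theorem}

The algorithm is that of \cite{JLS23}, run with a smaller oversampling parameter. Our contribution is the analysis of its sampling step. We use no lemma of \cite{JLS23} or \cite{Lee23}. Apart from textbook probability and three basic facts about mutual information, the only imported result is the standard routine for estimating leverage scores of a matrix, which serves only to compute the sampling probabilities.

\paragraph{Paper Organization.}
The rest of this section fixes notation, describes the sampling algorithm, outlines the proof, and discusses earlier work. Section~\ref{sec:over} computes the sampling probabilities. Section~\ref{sec:size} contains the new argument and completes the proof. Appendix~\ref{sec:gamma} supports a remark on related work and is not used elsewhere.

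\subsection{General Notation}
\label{sec:notation}

Logarithms are natural, $\|\cdot\|$ is the Euclidean norm, and $t_+:=\max\{t,0\}$. We write $\dagger$ for the pseudoinverse, $\nnz$ for the number of nonzero entries, and $\omega$ for the matrix multiplication exponent. Running times count arithmetic operations, and $\Ot$ hides factors polylogarithmic in the input size. \emph{With high probability in $n$} means with probability at least $1-n^{-C}$ for an arbitrary fixed $C\ge1$, on which the constants in Theorems~\ref{thm:main} and~\ref{thm:matrix} may depend.

We write $\Ent$ for entropy and $I(\cdot\,;\cdot)$ for mutual information, and use the following facts \cite{CT06}.
\begin{enumerate}
\item[(I1)] \emph{Data processing.} If $A\to A'\to A''$ is a Markov chain, then $I(A;A'')$ is at most each of $I(A;A')$ and $I(A';A'')$.
\item[(I2)] \emph{Chain rule.} If $W$ takes finitely many values and $A,A'$ are independent given $W$, then
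\[
I(W;A,A')=I(W;A)+I(W;A')-I(A;A').
\]
Indeed, $I(W;A,A')=I(W;A)+I(W;A'\mid A)$ and $I(W;A')=I(W,A;A')=I(A;A')+I(W;A'\mid A)$.
\item[(I3)] \emph{Gaussian capacity.} If $X\in\R^n$ has $\E\|X\|^2\le1$ and $\Gamma\sim N(0,\mI)$ is independent of $X$, then $I(X;X+t^{-1/2}\Gamma)\le\frac n2\log(1+t/n)$ for all $t>0$.
\end{enumerate}

\subsection{Matrix Hypergraphs}
\label{sec:matrix}

We work in the more general model of \cite{JLS23}. A \emph{matrix hypergraph} $\cG=(\cS,\mA)$ consists of a matrix $\mA\in\R^{m\times n}$ with rows $a_1,\dots,a_m$ and a partition $\cS=\{S_1,\dots,S_k\}$ of $[m]$ into hyperedges. Put
\[
g_i(x):=\max_{j\in S_i}|\ip{a_j}{x}|,\qquad f_\cG(x):=\sum_{i\in[k]}g_i(x)^2 .
\]
We say that $\cG$ has \emph{$D$ directions} if its rows lie on at most $D$ lines through the origin. One can always take $D=m$. An ordinary hypergraph fits this model: give the hyperedge $S$ a row $\sqrt{v_S}\,(\vec1_a-\vec1_b)$ for each pair $\{a,b\}\subseteq S$. In that case one can take $D=n^2$, however many hyperedges there are.

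\begin{theorem}[Matrix hypergraph sparsification]
\label{thm:matrix}
Given $\cG=(\cS,\mA)$ with $\mA\in\R^{m\times n}$ and $\eps\in(0,1]$, one can compute in time $\Ot(\nnz(\mA)+n^\omega)$ a reweighted subhypergraph that, with high probability in $n$, is an $\eps$-spectral sparsifier of $\cG$ with $O(n\eps^{-2}\log m)$ hyperedges.
\end{theorem}

\subsection{Sampling by Group Leverage Score Overestimates}
\label{sec:sampling}

The next definition keeps the two properties of the overestimates of \cite{JLS23} that sampling requires.

\begin{definition}[Overestimates]
\label{def:over}
A vector $\tau\in\R^k_{>0}$ is an \emph{overestimate} for $\cG$ if some positive semidefinite matrix $\mM$ satisfies
\[
x^\top\mM x\le f_\cG(x)\quad\text{and}\quad g_i(x)^2\le\tau_i\,x^\top\mM x\qquad\text{for all }x\in\R^n,\ i\in[k].
\]
\end{definition}

Given an overestimate, Algorithm~\ref{alg:sample} keeps at most $\rho\|\tau\|_1$ hyperedges in expectation. We will find $\tau$ with $\|\tau\|_1=O(n)$ and show that $\rho=O(\eps^{-2}\log(nD))$ is enough.

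\begin{algorithm}[ht]
\caption{$\mathtt{Subsample}(\cG,\tau,\rho)$}
\label{alg:sample}
$p_i\gets\min\{1,\rho\tau_i\}$ for each $i\in[k]$\;
Independently for each $i$, let $\xi_i\gets1/p_i$ with probability $p_i$, and $\xi_i\gets0$ otherwise\;
\Return the hypergraph $\cH$ with energy $f_\cH=\sum_i\xi_ig_i^2$\;
\end{algorithm}

\subsection{Overview of Resampling}
\label{sec:overview}

Symmetrization reduces the analysis to bounding $\ip{s}{q(x)}$ uniformly in $x$, where $s$ is a vector of random signs and $q(x):=(g_i(x)^2)_{i\in[k]}$. Let $X$ be a vector chosen after seeing $s$ so as to make this large. A random vector can correlate with $s$ only to the extent that it carries information about $s$. So suppose $X_0,X_1,\dots$ are random approximations to $X$, where $X_\ell$ carries information $J_\ell$ about $X$ and $q(X_\ell)$ is at root-mean-square distance $d_\ell$ from $q(X)$. Summing over increments bounds the correlation by roughly
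\[
\sum_\ell\sqrt{J_\ell}\,d_\ell\le\Big(\sum_\ell2^{-\ell}J_\ell\Big)^{1/2}\Big(\sum_\ell2^\ell d_\ell^2\Big)^{1/2}.
\]
About $\log n$ levels matter, and bounding each term separately would lose this factor in both sums. We avoid both losses by the choice of $X_\ell$. Observe $2^\ell$ noisy copies of $X$ and draw $X'$ from the posterior. Then observe $2^\ell$ noisy copies of $X'$ and draw $X_\ell$ from the posterior.

The first sum telescopes. If $I_\ell$ is the information in $2^\ell$ copies, then taking two steps forces $J_\ell\le2I_\ell-I_{\ell+1}$.

For the second sum, $X$ and $X'$ are exchangeable, so it is enough to control how much $g_i$ can \emph{decrease} from $X$ to $X'$. This is governed by the one row attaining the maximum in $g_i(X)$, which is the same row at every level. We may therefore sum over levels first and pay for a union bound over directions only once. The rank never enters.

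\subsection{Related Work}
\label{sec:related}

\paragraph{Hypergraph sparsification.}
Earlier size bounds include $O(n^3\eps^{-2})$ \cite{SY19}, $O(nr^3\eps^{-2}\log n)$ \cite{BST19}, and $O(n\eps^{-4}\log^3n)$ \cite{KKTY21}. The closest works are \cite{JLS23,Lee23}, which adapt an argument of Rudelson \cite{Rud99}. Their analyses combine covering estimates with a growth functional built from uniform convexity. In \cite{JLS23} this also requires an auxiliary quasi-metric whose balls must be shown to be approximately convex. Our Theorem~\ref{thm:signs} plays the role of Lee's main inequality, and Lemmas~\ref{lem:transport}, \ref{lem:info} and~\ref{lem:dist} replace this machinery. Lee asked whether $\log r$ can be removed, as it can for cut sparsifiers \cite{CKN20}.

A preprint of Liu and Zhang \cite{LZ26} states the existence of sparsifiers of size $O(n\eps^{-2}\log n)$ and gives a short argument using the common set of vertex-pair directions. In the version we consulted, that argument rests on the inequality $\gamma_2(B_2^d,\alpha)=O(\E\,\alpha(\Gamma))$ for every seminorm $\alpha$ (their Theorem~3 and Lemma~7). This inequality fails for $\alpha=\|\cdot\|_\infty$, as Appendix~\ref{sec:gamma} shows. Theorem~\ref{thm:main} establishes the bound they state by a different argument.

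\paragraph{Information-theoretic bounds on suprema.}
Lemma~\ref{lem:transport} is the inequality of Russo and Zou \cite{RZ16} and Xu and Raginsky \cite{XR17}, combined with Marton's device of conditioning on the bad event \cite{Mar86}. Such inequalities were applied along a sequence of approximations in \cite{AAV18}, and along random approximations in \cite{ZTL22}. Gaussian observations and their posteriors underlie recent work on majorizing measures \cite{Zad26,PZ26}. Closest to our method, Khribch and Ch\'erief-Abdellatif \cite{KC26} bound a correlation by observing the maximizer at increasing precision and applying Cauchy--Schwarz across levels.

Several smaller ingredients are also known. One resampling step is a step of the proximal sampler \cite{LST21}. The information shared by two batches of observations is the predictive information of \cite{BNT01}. Keeping only one side of an exchangeable difference is familiar from Efron--Stein bounds for suprema \cite{BLM13}. What we believe to be new is the use of two steps to make the information telescope (Lemma~\ref{lem:info}), and the bound on the summed distances (Lemma~\ref{lem:dist}).

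\paragraph{Future work.}
Independent sampling needs the factor $\log n$ already for graphs, where other methods achieve $O(n\eps^{-2})$ edges \cite{BSS12}. Our argument does not address whether hypergraphs have sparsifiers of that size.

\section{Group Leverage Score Overestimates}
\label{sec:over}

Here we compute overestimates of total size $O(n)$. The iteration is due to \cite{JLS23}, building on \cite{CCLY19}, and the reduction to stars is from \cite{KKTY21}. We give a direct proof, in which the AM--GM inequality replaces the log-convexity lemma used there. Zero rows and empty hyperedges do not affect the energy, so we delete them from the input.

The \emph{leverage score} of a row $b_j$ of a matrix $\mB$ is $\sigma_j:=b_j^\top(\mB^\top\mB)^\dagger b_j$. Leverage scores sum to the rank of $\mB$, and Cauchy--Schwarz gives $\ip{b_j}{x}^2\le\sigma_j\|\mB x\|^2$.

\begin{theorem}[Leverage score estimation \cite{SS11,KLP16,LMP13,CLMMPS15}]
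\label{thm:lev}
Given $\mB\in\R^{m\times n}$ and $\delta\in(0,1/2)$, one can compute $\tilde\sigma\in\R^m$ such that, with probability at least $1-\delta$, $\sigma_j\le\tilde\sigma_j\le2\sigma_j$ for all $j$. The time is $\Ot((\nnz(\mB)+n^\omega)\log(1/\delta))$ in general, and $\Ot(m\log(1/\delta))$ if $\mB$ is the weighted incidence matrix of a graph.
\end{theorem}

(The stated dependence on $\delta$ comes from taking coordinatewise medians of independent runs.)

\begin{algorithm}[ht]
\caption{$\mathtt{Overestimate}(\cG=(\cS,\mA))$}
\label{alg:over}
$T\gets\max\{1,\lceil\log_2\max_i|S_i|\rceil\}$, and $w^{(1)}_j\gets1/|S_i|$ for $i\in[k]$, $j\in S_i$\;
\For{$t=1,\dots,T$}{
$\tilde\sigma^{(t)}\gets$ the estimates of Theorem~\ref{thm:lev} for the matrix with rows $(w^{(t)}_j)^{1/2}a_j$\;
$z_i^{(t)}\gets\sum_{j\in S_i}\tilde\sigma^{(t)}_j$ and $w_j^{(t+1)}\gets\tilde\sigma_j^{(t)}/z_i^{(t)}$ for $i\in[k]$, $j\in S_i$\;
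}
\Return $\tau:=\frac2T\sum_{t=1}^Tz^{(t)}$\;
\end{algorithm}

\begin{theorem}[Computing overestimates]
\label{thm:over}
With high probability in $n$, an overestimate with $\|\tau\|_1\le16n$ can be computed in time $\Ot(\nnz(\mA)+n^\omega)$ for a matrix hypergraph, and in time $\Ot(\sum_{S\in E}|S|)$ for an ordinary hypergraph.
\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg:over}, giving each call to Theorem~\ref{thm:lev} failure probability $n^{-C}/T$, and assume all calls succeed. Then all weights are positive and $\|\tau\|_1\le4n$.

Let $Q_t(x):=\sum_jw_j^{(t)}\ip{a_j}{x}^2$. The weights in each hyperedge sum to one, so $Q_t\le f_\cG$. For $j\in S_i$ we have
\[
w_j^{(t)}\ip{a_j}{x}^2\le\tilde\sigma_j^{(t)}Q_t(x)=w_j^{(t+1)}z_i^{(t)}Q_t(x).
\]
Multiply these inequalities over $t$, note that $w_j^{(T+1)}/w_j^{(1)}\le|S_i|\le2^T$, and take $T$-th roots. By AM--GM,
\[
\ip{a_j}{x}^2\le2\Big(\prod_tz_i^{(t)}\Big)^{1/T}\Big(\prod_tQ_t(x)\Big)^{1/T}\le\tau_i\cdot\frac1T\sum_tQ_t(x).
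\]
Thus Definition~\ref{def:over} holds with $x^\top\mM x=\frac1T\sum_tQ_t(x)$.

For an ordinary hypergraph, choose a center in each hyperedge and keep only the rows for pairs containing it. These rows form a weighted incidence matrix with fewer than $\sum_S|S|$ rows. The resulting functions $g_i^\star$ satisfy $g_i^\star\le g_i\le2g_i^\star$ by the triangle inequality. So if $\tau$ is the overestimate computed for these rows, then $4\tau$ is an overestimate for $\cG$, with the same $\mM$.
\end{proof}

\section{Size Bound from Resampling}
\label{sec:size}

The goal of this section is the following guarantee for Algorithm~\ref{alg:sample}.

\begin{theorem}[Sampling]
\label{thm:sample}
There is an absolute constant $C_1\ge1$ with the following property. Let $\cG$ be a matrix hypergraph in $\R^n$ with $D$ directions and overestimate $\tau$, let $\eps,\delta\in(0,1]$, and put $\rho:=C_1\eps^{-2}\log(4nD/\delta)$. Then $\mathtt{Subsample}(\cG,\tau,\rho)$ is an $\eps$-spectral sparsifier of $\cG$ with probability at least $1-\delta$.
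\end{theorem}

We deduce it in Section~\ref{sec:finish} from an inequality for random signs, which we prove first.

\begin{theorem}[Random signs]
\label{thm:signs}
There is an absolute constant $C_0\ge2$ with the following property. Let $\cG$ be a matrix hypergraph in $\R^n$ with $D$ directions, all of whose rows have norm at most $\kappa$, and let $L\ge\log(3nD)$. If $s$ is uniform on $\{\pm1\}^k$, then with probability at least $1-2e^{-L}$,
\[
\Big|\sum_{i\in[k]}s_ig_i(x)^2\Big|\le C_0\kappa\sqrt L\,\big(\|x\|^2+f_\cG(x)\big)\qquad\text{for all }x\in\R^n .
\]
\end{theorem}

\subsection{The Resampling Chain}
\label{sec:chain}

Fix the data of Theorem~\ref{thm:signs}. We may assume $\kappa>0$, and we note that $L\ge1$. Put $q_i(x):=g_i(x)^2$ and $B:=\{x:\|x\|^2+f_\cG(x)\le1\}$. Since $q_i(x)\le\kappa^2\|x\|^2$, every $x\in B$ satisfies
\begin{equation}
\label{eq:ball}
\|x\|\le1,\qquad\sum_iq_i(x)\le1,\qquad\|q(x)\|\le\kappa .
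\end{equation}
Let $\Omega$ be the set of sign vectors $s$ for which some $x\in B$ has $\ip{s}{q(x)}>C_0\kappa\sqrt L$. By homogeneity and the symmetry $s\mapsto-s$, it suffices to show that $|\Omega|<e^{-L}2^k$.

Suppose instead that $|\Omega|\ge e^{-L}2^k$, and fix one witness $x$ for each element of $\Omega$. \emph{Until the end of the proof of Theorem~\ref{thm:signs}, $s$ is uniform on $\Omega$ and $X\in B$ is its witness.} Then $X$ takes finitely many values, and
\begin{equation}
\label{eq:bad}
\E\ip{s}{q(X)}>C_0\kappa\sqrt L .
\end{equation}
We will contradict \eqref{eq:bad}. Correlations with $s$ are bounded as follows.

\begin{lemma}[Correlation requires information]
\label{lem:transport}
Every random vector $Z\in\R^k$ that takes finitely many values, and is defined jointly with $s$, satisfies
\[
\E\ip{s}{Z}\le\sqrt{2\,(L+I(s;Z))\,\E\|Z\|^2}.
\]
\end{lemma}

\begin{proof}
For $\lambda>0$ and each value $z$ of $Z$, Jensen's inequality and $\cosh t\le e^{t^2/2}$ give
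\[
\lambda\,\E[\ip{s}{z}\mid Z=z]+\Ent(s\mid Z=z)\le\log\sum_{s'\in\{\pm1\}^k}e^{\lambda\ip{s'}{z}}\le k\log2+\frac{\lambda^2\|z\|^2}2 .
\]
Average over $z$ and use $\Ent(s\mid Z)=\log|\Omega|-I(s;Z)\ge k\log2-L-I(s;Z)$. This gives $\lambda\E\ip{s}{Z}\le L+I(s;Z)+\lambda^2\E\|Z\|^2/2$. Now optimize over $\lambda$.
\end{proof}

\begin{definition}[Resampling]
\label{def:resample}
For $\ell\ge0$, a \emph{level-$\ell$ observation} of a point $x$ is a list of $2^\ell$ independent samples from $N(x,L^{-1}\mI)$. Let $\mu_y$ be the conditional law of $X$ given that a level-$\ell$ observation of $X$ equals $y$. A \emph{level-$\ell$ step} from $x$ draws an observation $y$ of $x$ and moves to a sample from $\mu_y$. Two such steps from $X$, with fresh randomness, form a Markov chain
\begin{equation}
\label{eq:chain}
X\to\mY\to X'\to\mY'\to X_\ell .
\end{equation}
Given $X$, the chains for different $\ell$ are independent of each other and of $s$. Define
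\[
J_\ell:=I(X;X_\ell),\qquad d_\ell:=\big(\E\|q(X)-q(X_\ell)\|^2\big)^{1/2}.
\]
\end{definition}

Given $\mY$, the points $X$ and $X'$ are independent and identically distributed. Hence $(X',\mY)$ has the law of $(X,\mY)$, and the three pairs $(X,X')$, $(X',X)$, $(X',X_\ell)$ have the same law.

\subsection{Bounding the Information and the Distances}
\label{sec:bounds}

\begin{lemma}[Information]
\label{lem:info}
We have $\sum_{\ell\ge0}2^{-\ell}J_\ell\le L$, and $J_\ell\le n\ell+L$ for every $\ell\ge0$.
\end{lemma}

\begin{proof}
Let $I_\ell$ be the mutual information between $X$ and a level-$\ell$ observation of it. In \eqref{eq:chain}, the point $X'$ has the law of $X$, and given $X'$ the lists $\mY$ and $\mY'$ are independent level-$\ell$ observations of $X'$. Together they form a level-$(\ell+1)$ observation. So (I1) and (I2) give
\[
J_\ell\le I(\mY;\mY')=I(X';\mY)+I(X';\mY')-I(X';\mY,\mY')=2I_\ell-I_{\ell+1}.
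\]
Multiplying by $2^{-\ell}$ and summing, the right side telescopes, and $\sum_\ell2^{-\ell}J_\ell\le2I_0$.

The mean of the $2^\ell$ samples is a sufficient statistic, and its noise has covariance $(2^\ell L)^{-1}\mI$. By (I3),
\[
I_\ell\le\frac n2\log\Big(1+\frac{2^\ell L}n\Big)\le\frac n2\log\Big(2^\ell\Big(1+\frac Ln\Big)\Big)\le n\ell+\frac L2 .
\]
Both claims follow, the second because $J_\ell\le I_\ell$ by (I1).
\end{proof}

\begin{lemma}[Distances]
\label{lem:dist}
For every integer $h\ge1$ we have $\sum_{\ell=0}^{h-1}2^\ell d_\ell^2\le512\,\kappa^2(1+h/L)$.
\end{lemma}

\begin{proof}
Let $U$ be a set of at most $D$ unit vectors such that every row is a multiple of one of them. Choose a row $a$ attaining the maximum in $g_i(X)$, and let $u_i\in U$ be its direction. Thus $u_i$ is a function of $X$ alone. For every $y\in\R^n$,
\[
q_i(X)-q_i(y)\le\ip{a}{X}^2-\ip{a}{y}^2\le2\ip{a}{X}\ip{a}{X-y},
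\]
and so $(q_i(X)-q_i(y))_+^2\le4\kappa^2q_i(X)\ip{u_i}{X-y}^2$. At level $\ell$, the triangle inequality in $L^2$ and the equalities in law after Definition~\ref{def:resample} give
\begin{equation}
\label{eq:onesided}
d_\ell^2\le4\,\E\|q(X)-q(X')\|^2=8\,\E\sum_i(q_i(X)-q_i(X'))_+^2\le32\kappa^2\,\E\sum_iq_i(X)\ip{u_i}{X-X'}^2 .
\end{equation}

The right side depends only on the law of $(X,X')$. To evaluate it, we may therefore generate the first observations at all levels from a single sequence $Y_1,Y_2,\dots$ of independent samples from $N(X,L^{-1}\mI)$. Let $\cF_\ell$ be the $\sigma$-field generated by the first $2^\ell$ samples, with $\cF_{-1}$ trivial. Exactly $b_\ell:=\lceil2^{\ell-1}\rceil$ samples are new at level $\ell$. Their mean is
\[
\bar Y_\ell=X+(b_\ell L)^{-1/2}\Gamma_\ell,
\]
where $\Gamma_\ell\sim N(0,\mI)$ is independent of $(X,\cF_{\ell-1})$. For $u\in U$ put $V_\ell(u):=\E[\ip{u}{\Gamma_\ell}^2\mid\cF_\ell]$.

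Given $(X,\cF_\ell)$, the law of $X'$ is the law of $X$ given $\cF_\ell$. Since $\bar Y_\ell$ is $\cF_\ell$-measurable, it follows that $\E[\ip{u}{\bar Y_\ell-X'}^2\mid X,\cF_\ell]=V_\ell(u)/(b_\ell L)$. Writing $X-X'=(X-\bar Y_\ell)+(\bar Y_\ell-X')$, we obtain
\[
\E\big[\ip{u}{X-X'}^2\mid X,\cF_\ell\big]\le\frac4{2^\ell L}\big(\ip{u}{\Gamma_\ell}^2+V_\ell(u)\big)\qquad\text{for all }u\in U.
\]
Apply this with $u=u_i$ in \eqref{eq:onesided}, and note that $\E[\ip{u_i}{\Gamma_\ell}^2\mid X]=1$. Because $u_i$ does not depend on $\ell$ and $\sum_iq_i(X)\le1$, summing over $\ell$ gives
\begin{equation}
\label{eq:summed}
L\sum_{\ell<h}2^\ell d_\ell^2\le128\kappa^2\,\E\sum_iq_i(X)\sum_{\ell<h}\big(1+V_\ell(u_i)\big)\le128\kappa^2\Big(h+\E\max_{u\in U}\sum_{\ell<h}V_\ell(u)\Big).
\end{equation}

Fix $u\in U$. The variable $V_\ell(u)$ is $\cF_\ell$-measurable, and Jensen's inequality gives
\[
\E\big[e^{V_\ell(u)/4}\mid\cF_{\ell-1}\big]\le\E\big[e^{\ip{u}{\Gamma_\ell}^2/4}\mid\cF_{\ell-1}\big]=\sqrt2 .
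\]
Iterating, $\E\exp(\frac14\sum_{\ell<h}V_\ell(u))\le2^{h/2}$. Summing over $u\in U$ and using Jensen's inequality again, the expected maximum in \eqref{eq:summed} is at most $4\log(2^{h/2}D)\le2h+4L$. The lemma follows.
\end{proof}

It remains to add up the increments.

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
Set $X_{-1}:=0$ and $J_{-1}:=0$, and put $d_{-1}:=(\E\|q(X)\|^2)^{1/2}$, which is at most $\kappa$ by \eqref{eq:ball}. For $\ell\ge0$ let
\[
Z_\ell:=q(X_\ell)-q(X_{\ell-1}),\qquad\alpha_\ell:=L+J_\ell+J_{\ell-1},\qquad\beta_\ell:=d_\ell+d_{\ell-1}.
\]
Then $\E\|Z_\ell\|^2\le\beta_\ell^2$. By (I1) and (I2), $I(s;Z_\ell)\le I(X;X_\ell,X_{\ell-1})\le J_\ell+J_{\ell-1}$. Lemma~\ref{lem:dist} shows that $d_\ell\to0$, so Lemma~\ref{lem:transport} yields
\begin{equation}
\label{eq:increments}
\E\ip{s}{q(X)}=\sum_{\ell\ge0}\E\ip{s}{Z_\ell}\le\sum_{\ell\ge0}\sqrt{2\alpha_\ell}\,\beta_\ell .
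\end{equation}
By Lemmas~\ref{lem:info} and~\ref{lem:dist}, for every $h\ge1$,
\begin{equation}
\label{eq:twosums}
\sum_{\ell\ge0}2^{-\ell}\alpha_\ell\le4L,\qquad\sum_{\ell<h}2^\ell\beta_\ell^2=O\big(\kappa^2(1+h/L)\big).
\end{equation}
Take $h=\lceil4L\rceil$. By Cauchy--Schwarz, the terms of \eqref{eq:increments} with $\ell<4L$ sum to $O(\kappa\sqrt L)$.

Now let $\ell\ge4L$. Lemma~\ref{lem:info} gives $\alpha_\ell\le3n\ell$, and \eqref{eq:twosums} with $h=\ell+1$ gives $\beta_\ell^2=O(\kappa^2\ell\,2^{-\ell})$. Also $n\le e^L\le2^{\ell/2}$. So the $\ell$-th term is $O(\kappa\ell\,2^{-\ell/4})$, and these terms sum to $O(\kappa)$.

Altogether $\E\ip{s}{q(X)}=O(\kappa\sqrt L)$, with an absolute constant that does not involve $C_0$. Choosing $C_0$ larger than this constant contradicts \eqref{eq:bad}.
\end{proof}

\subsection{From Random Signs to Sampling}
\label{sec:finish}

We finish with the classical device of comparing the sample with an independent copy \cite{VC71}.

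\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Let $\mM$ be as in Definition~\ref{def:over}. Every row is orthogonal to $\ker\mM$, so we may restrict to the range of $\mM$ and change variables to make $\mM=\mI$. This increases neither the dimension nor the number of directions. Now
\[
\|x\|^2\le f_\cG(x)\quad\text{for all }x,\qquad\|a_j\|^2\le\tau_i\quad\text{for }j\in S_i .
\]
Put $L:=\log(4nD/\delta)$, $\eta:=\eps/6$, and $C_1:=36C_0^2$, so that $C_0\sqrt{L/\rho}=\eta$.

Let $\cH$ and $\cH'$ be independent outputs, with weights $\xi$ and $\xi'$. The differences $\xi_i-\xi_i'$ are independent and symmetric, so we may write them as $s_ic_i$, where $c_i:=|\xi_i-\xi_i'|$ and $s$ is a uniform sign vector independent of $c$. If $p_i=1$ then $c_i=0$, and otherwise $c_i\le1/(\rho\tau_i)$. Condition on $c$ and multiply the rows of $S_i$ by $\sqrt{c_i}$. The new rows have norm at most $\rho^{-1/2}$. By Theorem~\ref{thm:signs} and $c_i\le\xi_i+\xi_i'$, with probability at least $1-2e^{-L}$,
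\begin{equation}
\label{eq:ghost}
|f_\cH(x)-f_{\cH'}(x)|\le\eta\,\big(f_\cG(x)+f_\cH(x)+f_{\cH'}(x)\big)\qquad\text{for all }x .
\end{equation}

Fix an outcome $\cH$ that is not an $\eps$-spectral sparsifier. Since $f_\cH$ vanishes wherever $f_\cG$ does, there is an $x$ with $f_\cG(x)=1$ and $\Delta:=|f_\cH(x)-1|>\eps$. For this $x$, the variable $f_{\cH'}(x)$ has mean $1$ and variance at most
\[
\sum_{i:\,p_i<1}\frac{g_i(x)^4}{\rho\tau_i}\le\frac{\|x\|^2f_\cG(x)}{\rho}\le\frac1\rho\le\frac{\eta^2}4 .
\]
By Chebyshev's inequality, $|f_{\cH'}(x)-1|\le\eta$ with probability at least $1/2$. In that event \eqref{eq:ghost} fails. Otherwise we would have $\Delta\le\eta+\eta(3+\Delta+\eta)$, which for $\eta\le1/6$ forces $\Delta\le5\eta<\eps$. Therefore $\cH$ fails to be an $\eps$-spectral sparsifier with probability at most $2\cdot2e^{-L}\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:matrix}]
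Let $\delta:=n^{-C}/3$. Use Theorem~\ref{thm:over} to compute, with failure probability at most $\delta$, an overestimate with $\|\tau\|_1\le16n$. Then run Algorithm~\ref{alg:sample}, which takes time $O(k)$, with $\rho$ as in Theorem~\ref{thm:sample}. The output is an $\eps$-spectral sparsifier except with probability $\delta$. Its expected size is at most $16n\rho$, so by the Chernoff bound its size is at most $32n\rho$ except with probability $e^{-16n\rho/3}\le\delta$.

For Theorem~\ref{thm:main} take $D=n^2$, so that $\rho=O(\eps^{-2}\log n)$. The rows for all pairs in a hyperedge appear only in the analysis and are never written down. For Theorem~\ref{thm:matrix}, return $\cG$ itself if $m\le n$. Otherwise take $D=m$, so that $\rho=O(\eps^{-2}\log m)$.
\end{proof}

\appendix
\section{The Euclidean Ball in the Maximum Norm}
\label{sec:gamma}

This appendix justifies the remark on \cite{LZ26} in Section~\ref{sec:related}. Let $B_2^d$ be the Euclidean unit ball of $\R^d$. By definition, $\gamma_2(B_2^d,\|\cdot\|_\infty)$ is the infimum of $\sup_x\sum_{\ell\ge0}2^{\ell/2}\operatorname{diam}_\infty(P_\ell(x))$ over increasing sequences of partitions $P_\ell$ of $B_2^d$ into at most $2^{2^\ell}$ cells, where $P_\ell(x)$ is the cell containing $x$. A standard Gaussian vector has $\E\|\Gamma\|_\infty=O(\sqrt{\log d})$, whereas $\gamma_2$ can be of order at least $\log d$.

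\begin{lemma}
If $h\ge1$ is an integer and $d=4^h\sum_{j=1}^h4^j$, then $\gamma_2(B_2^d,\|\cdot\|_\infty)\ge h/2$.
\end{lemma}

\begin{proof}
Divide the coordinates into blocks of size $4^h$, with $4^j$ blocks of type $j$ for each $j\in[h]$. Form a random unit vector $X$ as follows: independently in each block of type $j$, set one uniformly random coordinate to $(h4^j)^{-1/2}$ and the others to zero.

Let $\ell_j:=2j+\lfloor\log_2h\rfloor$, so that $h4^j/2<2^{\ell_j}\le h4^j$. Two possible values of $X$ in a cell of diameter less than $(h4^j)^{-1/2}$ agree on all blocks of type $j$. Such a cell therefore has probability at most $2^{-2h4^j}$. Since $P_{\ell_j}$ has at most $2^{h4^j}$ cells, $X$ lies in such a cell with probability at most $2^{-h4^j}\le1/16$. Hence
\[
\E\,2^{\ell_j/2}\operatorname{diam}_\infty(P_{\ell_j}(X))\ge\frac{15}{16\sqrt2}>\frac12 .
\]
The levels $\ell_j$ are distinct, so summing over $j$ proves the lemma.
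\end{proof}

\end{document}
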